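# Finite f-invariant implies orbit equivalence to a Bernoulli shift

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every free ergodic action of a nonabelian free group with a finite generating partition and finite f-invariant is orbit equivalent to a Bernoulli shift. We deduce an entropy characterization of the stable orbit equivalence class of Bernoulli shifts over $\mathbb F_2$. This class contains all Bernoulli shifts over hyperbolic surface groups and over finitely generated nonamenable virtually free groups. In particular, Bernoulli shifts over the genus $g$ surface group and over $\mathbb F_{2g-1}$ are orbit equivalent.

## 1. Introduction

All actions preserve a probability measure, and Bernoulli shifts have nontrivial base. We abbreviate (stable) orbit equivalence as (S)OE.

**Previous results.** Bowen proved that all Bernoulli shifts over $\mathbb F_r$ are OE [B1], and that Bernoulli shifts over $\mathbb F_r$ and $\mathbb F_{r'}$ are SOE for $2\le r,r'<\infty$ [B2]. He also treated free products of infinite amenable groups. Meesschaert, Raum and Vaes [MRV] gave simpler proofs. The strongest later result we know is that properly ergodic countable-state Markov chains over $\mathbb F_r$ are OE to Bernoulli shifts [B5].

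In [B5, §1.1], Bowen asks for a characterization of this SOE class. He asks in particular whether it contains Bernoulli shifts over surface groups, and factors of Bernoulli shifts. The former are known to be treeable [CGMT], but treeability and cost do not determine an OE class.

**New results.** A *partition* is a measurable map with finite range. A *graphing* is a finite family $\Phi$ of measure-preserving partial bijections $\phi:D_\phi\to D'_\phi$ of $(X,\mu)$. Its cost is $\sum\mu(D_\phi)$, and it is a *treeing* if its graph is acyclic. Put
$$F_\Phi(\gamma)=H(\gamma)-\sum_{\phi\in\Phi}\mu(D_\phi)\,I_{D_\phi}(\gamma;\gamma\phi),$$
where $\gamma\phi=\gamma\circ\phi$ and $I_D$ is mutual information for the normalized measure on $D$.

Let $s=(s_1,\dots,s_r)$ be an action of $\mathbb F_r$ with a generating partition $\alpha$, and let $\alpha^{(k)}=\bigvee_{|g|\le k}\alpha g$. Bowen [B3] showed that $F_s(\alpha^{(k)})$ decreases to a limit $f(s)\ge-\infty$ independent of $\alpha$. This limit is the *f-invariant*.

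**Theorem A.** *Let $2\le r<\infty$. Every free ergodic action of $\mathbb F_r$ with a finite generating partition and $f>-\infty$ is OE to the Bernoulli shifts over $\mathbb F_r$.*

**Theorem B.** *An ergodic measure-preserving equivalence relation is SOE to a Bernoulli shift over $\mathbb F_2$ if and only if it has a treeing $\Phi$ of cost greater than $1$ that has a finite generating partition and satisfies $\inf_\gamma F_\Phi(\gamma)>-\infty$.*

**Theorem C.** *Let $\Gamma$ be a nonamenable group acting properly and cocompactly by isometries on the hyperbolic plane or on a locally finite tree. The following actions are SOE to the Bernoulli shifts over $\mathbb F_2$:*

1. *every Bernoulli shift over $\Gamma$;*
2. *every free ergodic action of $\Gamma$ that has a finite generating partition and is a factor of, or more generally is weakly contained in, a Bernoulli shift.*

*Two such actions, of groups $\Gamma$ and $\Gamma'$, are OE if and only if $\Gamma$ and $\Gamma'$ have the same rational Euler characteristic.*

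Theorem C extends the main theorem of [B2] to closed hyperbolic surface groups, hyperbolic triangle groups and $\mathrm{SL}_2(\mathbb Z)$, among others. It answers the surface group question. We do not settle the case of arbitrary treeable groups, or of factors with no finite generating partition.

**Method and credit.** As in [B2], we permute the heads of edges. A marriage-lemma coding in the style of Ornstein and Krieger lets us trade mutual information across edges for storage space, with no loss (§3). The main new step (§4) changes the statistics at arbitrarily many scales while moving only a fraction $\sqrt{2\delta}$ of the edges, where $\delta$ is the total change in $F$. This bound is analogous to Marton's transportation inequality. A back-and-forth argument then gives Theorem A. The counting in §7 adapts [B4].

## 2. Preliminaries

Null sets are ignored, and $\|\cdot\|$ is total variation distance. We use these facts about cost [G]:

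- A graphing is a treeing if and only if it attains the cost of the relation it generates.
- A relation with a treeing of cost $1$ is hyperfinite.
- For ergodic $\mathcal R$, $\operatorname{cost}(\mathcal R|Y)-1=(\operatorname{cost}\mathcal R-1)/\mu(Y)$. Hence SOE ergodic relations with the same cost in $(1,\infty)$ are OE.

Let $\mathcal B_\Phi(\gamma)$ be the smallest $\Phi^{\pm1}$-invariant $\sigma$-algebra containing $\gamma$ and all $D_\phi,D'_\phi$. We say $\gamma$ *generates* if this is the full $\sigma$-algebra. We say $\gamma$ is *adapted* if all $D_\phi,D'_\phi$ are unions of its atoms. Partially defined partitions are extended by a dummy symbol.

Following Seward [S], a partial bijection is *$(\Phi,\gamma)$-expressible* if its domain splits into countably many sets of $\mathcal B_\Phi(\gamma)$, on each of which it is a word in $\Phi^{\pm1}$. Such a map and its inverse preserve every $\Phi^{\pm1}$-invariant $\sigma$-algebra containing $\mathcal B_\Phi(\gamma)$. If $\Phi$ is ergodic, any two sets of equal measure in $\mathcal B_\Phi(\gamma)$ are related by an expressible bijection: enumerate the words and match greedily.

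**Lemma 2.1** (compare [B3]).

(a) $F_\Phi(\gamma\vee\xi)\le F_\Phi(\gamma)+H(\xi|\gamma)$.

(b) *If $\gamma$ is adapted and refines $\xi$, and $\phi\in\Phi^{\pm1}$, then $F_\Phi(\gamma\vee\xi\phi)\le F_\Phi(\gamma)$.*

(c) *If $\gamma$ is adapted, $\omega$ is $\mathcal B_\Phi(\gamma)$-measurable and $\varepsilon>0$, then some $\gamma'$ refining $\gamma\vee\omega$ has $F_\Phi(\gamma')\le F_\Phi(\gamma)+\varepsilon$.*

*Proof.* Refining cannot decrease mutual information, which gives (a). In (b), put $D=D_\phi$. The entropy term increases by $\mu(D)H_D(\xi\phi|\gamma)$. This is offset by
$$I_D(\gamma\vee\xi\phi;\gamma\phi)=I_D(\gamma;\gamma\phi)+H_D(\xi\phi|\gamma).$$
For (c), iterate (b) until the conditional entropy of $\omega$ is below $\varepsilon$, and apply (a). ∎

Note that $f(s)$ is the infimum of $F_s$ over generating partitions. By (a), $F_s(\gamma)\ge f(s)-H(\alpha)$ for every $\gamma$ if $\alpha$ generates. So $f(s)>-\infty$ exactly when $F_s$ is bounded below.

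## 3. Rewiring

In §§3–4, fix $r\ge2$, $c\in\mathbb R$ and an ergodic relation $\mathcal R$ on $(X,\mu)$. Let $\mathfrak S$ be the set of free actions $s$ of $\mathbb F_r$ with orbit relation $\mathcal R$, a finite generating partition, and $f(s)=c$. Put
$$d(s,s')=\max_i\mu(s_i\ne s'_i).$$
Given $s\in\mathfrak S$, an index $i$ and $U\subset X$, write $\Psi_U=\{s_j:j\ne i\}\cup\{s_i|_U\}$.

The first lemma is a variant of the invariance of $f$ under bounded OE [BL].

**Lemma 3.1.** *Let $\sigma$ be an automorphism of $X$ that fixes $U$ pointwise and is $(\Psi_U,\omega)$-expressible for some partition $\omega$. Replacing $s_i$ by $s_i\sigma$ gives an action $s'\in\mathfrak S$.*

*Proof.* The graphing $\Psi=\Psi_U$ is part of both $s$ and $s'$. So $s'$ generates $\mathcal R$, and it is free because it attains the cost.

Let $\gamma$ generate for $s$, refine $\omega$, and be adapted to $\Psi$. By Lemma 2.1(c), the infimum of $F_s$ over such $\gamma$ is $c$. The algebra $\mathcal B_{s'}(\gamma)$ is invariant under $\Psi$, hence under $\sigma$, hence under $s$. Thus $\gamma$ generates for $s'$.

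With $V=X\setminus U$, we have
$$F_s(\gamma)=F_\Psi(\gamma)-H(1_U)-\mu(V)I_V(\gamma;\gamma s_i),$$
and likewise for $s'$. Choose $\gamma'$ refining $\gamma\vee\gamma\sigma$ with $F_\Psi(\gamma')\le F_\Psi(\gamma)+\varepsilon$. Since
$$I_V(\gamma';\gamma's_i\sigma)\ge I_V(\gamma\sigma;\gamma s_i\sigma)=I_V(\gamma;\gamma s_i),$$
we get $F_{s'}(\gamma')\le F_s(\gamma)+\varepsilon$. Hence $f(s')\le f(s)$, and equality follows by symmetry. ∎

**Lemma 3.2.** *There are sets $U$ of arbitrarily small measure for which $\Psi_U$ is ergodic.*

*Proof.* Let $\mathcal I$ be the $\sigma$-algebra of sets invariant under all $s_j$ with $j\ne i$, and let $\mathcal J=s_i^{-1}\mathcal I$. By freeness, the conditional measures over $\mathcal I$ and over $\mathcal J$ are nonatomic.

Fix $\tau\in(0,1)$ and increasing partitions $\mathcal P_n$ that separate points. Form $U_n$ by selecting each atom of $\mathcal P_n$ independently with probability $\tau$. For $\mathcal K\in\{\mathcal I,\mathcal J\}$ and $|h|\le1$,
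$$\mathbb E\,\big\|E_{\mathcal K}((1_{U_n}-\tau)h)\big\|_2^2\le\sum_{P\in\mathcal P_n}\|E_{\mathcal K}1_P\|_2^2\longrightarrow0 .$$
Passing to a subsequence, we can fix sets $U_n$ with $E_{\mathcal K}((1_{U_n}-\tau)h)\to0$ in $L^2$ for both $\mathcal K$ and all $h\in L^2$. In particular $\mu(U_n)\to\tau$.

Let $g\in L^2$ have mean zero. Let $g_n$ be its projection to the $\Psi_{U_n}$-invariant functions, and let $g_\infty$ be a weak limit point. The function $g_n$ is $\mathcal I$-measurable and $g_ns_i$ is $\mathcal J$-measurable. Along a subsequence, therefore,
$$0=\int1_{U_n}h\,(g_n-g_ns_i)\longrightarrow\tau\int h\,(g_\infty-g_\infty s_i).$$
So $g_\infty$ is $s$-invariant, and hence zero. It follows that $\|g_n\|_2^2=\langle g_n,g\rangle\to0$.

Thus some set of measure less than $2\tau$ makes the projection of $g$ smaller than $\tau$ in norm. Apply this to a dense sequence of functions $g$, each repeated infinitely often, with values of $\tau$ having small sum. The union of the resulting sets works. ∎

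The *type* of a word is its empirical distribution.

**Lemma 3.3.** *Given a partition $\Xi:X\to C$ and $\varepsilon>0$, there are sets $U,B$, a partition $\omega$ that determines $U$ and has $H(\omega)<\varepsilon$, an integer $N>1/\varepsilon$, and $(\Psi_U,\omega)$-expressible injections*
$$\theta_1,\dots,\theta_N:B\to X\setminus U$$
*with the following properties. Their images are disjoint and have total measure greater than $1-\varepsilon$. The type of $(\Xi(\theta_lx))_{l\le N}$ is independent of $x\in B$.*

*Proof.* Take a very small $U$ from Lemma 3.2. For some $j\ne i$, take a Rokhlin tower for $s_j$ with large height $L$ and small error set. Classify its base points by the type of $(\Xi,1_U)$ along their columns. There are at most $K=(L+1)^{2|C|}$ classes.

Cut each class into pieces of measure $1/(KL^2)$ and one smaller remainder. The columns over the remainders have total measure at most $1/L$. Let $B_1,\dots,B_M$ be the pieces, so $M\le KL$. Let $\omega$ record these pieces and $U$. Then $H(\omega)\le H(1_U)+O(L^{-1}\log L)$.

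Put $B=B_1$. By ergodicity of $\Psi_U$, there are expressible bijections $\psi_m:B\to B_m$. List the points $s_j^l\psi_mx$, for $0\le l<L$ and $m\le M$, in lexicographic order, omitting those in $U$. The length and the $\Xi$-type of this list do not depend on $x$. Its entries define the maps $\theta_l$. ∎

### Weights and realizations

A *weight* $W$ consists of a probability vector $\pi$ on a finite set $A$ and, for each $i\le r$, a probability vector $p_i$ on $A\times A\times M_i$ with both $A$-marginals equal to $\pi$. Here $M_i$ is a finite set of *marks*, omitted when it is a singleton. We call $\pi$ the vertex law and the $p_i$ the edge laws. Put
$$F(W)=\sum_iH(p_i)-(2r-1)H(\pi).$$

A *configuration* $(s,\gamma,m)$ consists of $s\in\mathfrak S$, a label map $\gamma:X\to A$, and maps $m_i:X\to M_i$. Its weight is given by the laws of the edge variables $e_i=(\gamma,\gamma s_i,m_i)$.

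Suppose $\gamma\vee m\vee Q$ generates for $s$. Apply Lemma 2.1 to adjoin first the $\gamma s_i$ and then $m$ and $Q$. For the weight $W$ of the configuration, this gives
$$c\le F(W)+H(Q).\tag{1}$$

An *$\ell$-realization* of a weight $W$ is a sequence of configurations $(s^n,\gamma^n,m^n)$ whose weights converge to $W$, for which there are partitions $Q^n$ satisfying
$$\gamma^n\vee m^n\vee Q^n\text{ generates for }s^n,\qquad F(W)+\limsup_n H(Q^n)\le\ell .$$
The ranges of the $Q^n$ may grow. We pass to subsequences freely.

Labels may be changed on sets of measure $o(1)$, since recording the old values in $Q^n$ adds only $o(1)$ entropy. In particular, letters of probability zero can be ignored. Passing from one realization to another *moves at most $\varepsilon$* if $\limsup d(s^n,s'^n)\le\varepsilon$.

**Proposition 3.4.** *Let $W=(p_i)$ and $W'=(p'_i)$ have the same vertex law. Let $\lambda_i$ be a coupling of $p_i$ and $p'_i$ in which the first coordinates agree. Any $\ell$-realization of $W$ can be changed into a $\max(\ell,F(W'))$-realization of $W'$, with the same labels $\gamma^n$, so that:*

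- *the law of $(e_i^n,e_i'^n)$ tends to $\lambda_i$;*
- *$s_i'^nx=s_i^nx$ whenever $\gamma^n(s_i'^nx)=\gamma^n(s_i^nx)$.*

In particular, maximal couplings move at most $\max_i\|p_i-p'_i\|$. If only the marks change, we can choose couplings that move $0$.

*Proof.* Treat one index at a time, beginning with those for which $H(p'_i)\le H(p_i)$. The intermediate weights then have $F\le\max(F(W),F(W'))$. So assume that only the index $i$ is being changed. Put
$$h=\ell-F(W),\qquad h'=\max\big(0,\,h+H(p_i)-H(p'_i)\big).$$
By a diagonal argument, it suffices to achieve $\limsup H(Q'^n)\le h'+\eta$ for a given $\eta>0$. Fix a finite probability vector $\kappa$ of entropy $h'+\eta$. We suppress $n$, and $o(1)$ refers to $n\to\infty$.

*The code.* Apply Lemma 3.3 to $\Xi=(e_i,Q):X\to C$, with $\varepsilon(1+\log|C|)=o(1)$. For $x\in B$, let $u,v,w,z$ be the words formed by $\gamma,\gamma s_i,m_i,Q$ along $\theta_1x,\dots,\theta_Nx$. Their joint type $\bar p$ is independent of $x$, so it is the law of $\Xi$ conditioned on $\bigcup_l\theta_lB$. Hence $(u,v,w)$ has type $p_i+o(1)$, and
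$$H(\bar p)\le H(p_i)+h+o(1).$$

For one such quadruple, choose by rounding words $v',w',z'$ such that
$$\big((u,v,w),(u,v',w'),z'\big)\ \text{ has type }\ \lambda_i\otimes\kappa+o(1).$$
After changing $o(N)$ letters, $v'$ has exactly the same type as $v$. Let $\bar\lambda$ be the joint type of all seven words, and $\bar p'$ that of $(u,v',w',z')$. Then
$$H(\bar p')\ge H(p_i)+h+\eta-o(1).$$
The alphabet of $\bar p'$ is fixed and $N\to\infty$. So for large $n$ there are more words of type $\bar p'$ than of type $\bar p$.

For each possible $u$, let $P_u$ be the set of triples $(v,w,z)$ completing it to type $\bar p$. Define $P'_u$ similarly from $\bar p'$. Then $|P_u|\le|P'_u|$. Join two triples when, together with $u$, they have type $\bar\lambda$. The coordinate permutations fixing $u$ act transitively on each side, so this nonempty bipartite graph is biregular. Hall's theorem gives an injection $\iota_u:P_u\to P'_u$ along its edges.

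*The new configuration.* For every pair $v,v'$ of equal type, fix a permutation $\tau$ with $v'_l=v_{\tau(l)}$, and with $\tau(l)=l$ whenever $v_l=v'_l$. For $x\in B$, put $(v',w',z')=\iota_u(v,w,z)$ and define
$$\sigma(\theta_lx)=\theta_{\tau(l)}x,\qquad m'_i(\theta_lx)=w'_l,\qquad Q_0(\theta_lx)=z'_l.$$
Outside $\bigcup_l\theta_lB$, let $\sigma$ be the identity, let $m_i'$ and $Q_0$ be constant, and let a partition $R$ record $\Xi$. Set
$$s'_i=s_i\sigma,\qquad Q'=Q_0\vee\omega\vee R.$$
The map $\sigma$ is $(\Psi_U,\omega\vee\Xi)$-expressible, so $s'\in\mathfrak S$ by Lemma 3.1. Since $\gamma(s'_i\theta_lx)=v'_l$, both listed properties hold. Also $H(Q')\le h'+\eta+o(1)$.

*Decoding.* The algebra $\mathcal B=\mathcal B_{s'}(\gamma\vee m'\vee Q')$ contains $\omega$ and is $\Psi_U$-invariant, so the maps $\theta_l^{\pm1}$ preserve it. Hence $u,v',w',z'$ are $\mathcal B$-measurable. By injectivity of $\iota_u$, so are $v,w,z,\tau$. Therefore $\mathcal B$ contains $m_i$ and $Q$, and it is invariant under $\sigma^{\pm1}$, hence under $s$. It is thus the full $\sigma$-algebra. ∎

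## 4. Changing many scales with few edges

Fix a sequence $t_1,t_2,\dots$ cycling through the generators of $\mathbb F_r$ and their inverses. Let $\beta$ be a partition for any action of $\mathbb F_r$, not necessarily free or ergodic. Define
$$\beta_0=\beta,\qquad\beta_k=(\beta_{k-1},\beta_{k-1}t_k).$$
A value of $\beta_k$ is a tuple of letters. We call its first entry the *root letter*. Let $W_k=(p_{k,i})$ be the unmarked weight of $\beta_k$, with vertex law $\pi_k$.

By Lemma 2.1(b), $F(W_k)$ decreases. For fixed $j$ and large $k$, the partition $\beta_k$ refines $\beta^{(j)}$ and is obtained from it by steps as in that lemma. Thus $F(W_k)\downarrow f$ if $\beta$ generates.

**Proposition 4.1.** *Suppose $F(W_0)+r\log2\le c$, and put $\delta=F(W_0)-F(W_K)$. Each of the following can be done while moving at most $\sqrt{2\delta}$ and keeping the root letters:*

(a) *change an $\ell$-realization of $W_K$ into an $\ell$-realization of $W_0$;*

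(b) *change a $c$-realization of $W_0$ into a $c$-realization of $W_K$.*

*Proof.* **Markov approximations.** The pair $(\beta_k,\beta_ks_i)$ lists $\beta_{k-1}g$ for $g\in\{t_k,1,s_i,t_ks_i\}$. These elements form a path in the Cayley tree, with three vertices if $t_k=s_i^{\pm1}$ and four otherwise. Let $q_{k,i}$ be the law of the Markov chain along this path with the same laws of consecutive pairs. It uniquely maximizes entropy subject to those pair laws, and
$$\mathrm{KL}(p_{k,i}\|q_{k,i})=H(q_{k,i})-H(p_{k,i}).$$
Both $p_{k,i}$ and $q_{k,i}$ project to $p_{k-1,i}$.

The weight $\widehat W_k=(q_{k,i})$ has vertex law $\pi_k$. Write $t_k=s_j^{\pm1}$ and $a=H(\pi_k)-H(\pi_{k-1})$. Passing from $W_{k-1}$ to $\widehat W_k$ adds $a$ to the $j$th edge entropy and $2a$ to each other edge entropy. Hence $F(\widehat W_k)=F(W_{k-1})$, and
$$\sum_{k=1}^K\sum_i\mathrm{KL}(p_{k,i}\|q_{k,i})=\delta.\tag{2}$$

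**Marks.** We use marks so that all $K$ steps move edges within the same small set. Fix $i$ and suppress it. Define functions on edge values by
$$\rho_0=1,\qquad\rho_k=\min\big(1,\ \rho_{k-1}\,q_k/p_k\big).$$
Here $\rho_{k-1}$ is evaluated at the projected edge value, and $\rho_k=1$ where $p_k=0$.

Let $\varphi(x)=x-1-\log x$. We have $\varphi(\min(1,x))\le\varphi(x)$ and
$$E_{p_k}[\rho_{k-1}q_k/p_k]\le E_{q_k}\rho_{k-1}=E_{p_{k-1}}\rho_{k-1}.$$
Consequently
$$E_{p_k}\varphi(\rho_k)\le E_{p_{k-1}}\varphi(\rho_{k-1})+\mathrm{KL}(p_k\|q_k).$$
Since $\varphi(x)\ge(1-x)^2/2$ on $(0,1]$, equation (2) gives
$$E_{p_K}(1-\rho_K)\le\sqrt{2\delta}.\tag{3}$$

Add a mark in $\{0,1\}$ to each edge law of $W_k$, equal to $1$ with conditional probability $\rho_k$. Call the result $W_k^*$. Define $\widehat W_k^*$ from $\widehat W_k$ using $\rho_{k-1}$ instead. Then $F(\widehat W_k^*)=F(W_{k-1}^*)$.

All these weights have $F\le F(W_0)+r\log2\le c$, and $\ell\ge c$ by (1). So Proposition 3.4 preserves $\ell$ when passing between them.

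Since $\rho_kp_k\le\rho_{k-1}q_k$, the edge laws of $W_k^*$ and $\widehat W_k^*$ have a coupling with the following property:

$(*)$ If the mark on the $W_k^*$ side is $1$, the two marked edge values are identical.

Indeed, put the mark-$1$ part on the diagonal, and couple the remainders over their common first marginal.

**Proof of (a).** First pass from $W_K$ to $W_K^*$, moving $0$. For $k=K,\dots,1$, pass from $W_k^*$ to $\widehat W_k^*$ using the couplings $(*)$.

Write the labels of the resulting realization as $(\gamma,\gamma^\sharp)$. By the support of $\widehat W_k$, we have $\gamma^\sharp=\gamma t_k$ outside measure $o(1)$, for the current action. So we can discard $\gamma^\sharp$, and we obtain an $\ell$-realization of $W_{k-1}^*$. The last weight $W_0^*$ is $W_0$ with constant marks.

By $(*)$, outside measure $o(1)$, an edge initially marked $1$ keeps its mark and its endpoint at every step. The bound follows from (3).

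**Proof of (b).** Given a $c$-realization of $W_{k-1}^*$, replace its labels $\gamma$ by $(\gamma,\gamma t_k)$, keeping the marks and $Q$. Let $V$ be a limit of the new weights. Its vertex law is $\pi_k$.

Each edge law of $V$ has prescribed laws of consecutive pairs, and a prescribed joint law of the old edge value and its mark. The unique entropy maximizer under these constraints is the corresponding edge law of $\widehat W_k^*$. On the other hand, (1) gives
$$F(V)\ge F(W_{k-1}^*)=F(\widehat W_k^*).$$
Hence $V=\widehat W_k^*$. Now pass to $W_k^*$ using the couplings $(*)$ in reverse.

After $K$ steps, remove the marks. Outside measure $o(1)$, an edge whose final mark was $1$ has never moved. Again (3) gives the bound. ∎

**Proposition 4.2.** *Let $\beta:X\to A$ generate for $s\in\mathfrak S$. Let $\beta':X'\to A$ generate for another action $s'$ of $\mathbb F_r$ with $f(s')=c$. Let their edge laws be $p_i,p'_i$, and put*
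$$\delta=F_s(\beta)-c,\qquad\delta'=F_{s'}(\beta')-c,\qquad\Delta=\max_i\|p_i-p'_i\|.$$
*There are $s^n\in\mathfrak S$, $\beta^n:X\to A$ and partitions $Q^n$ such that:*

- *$\beta^n\vee Q^n$ generates for $s^n$, and $H(Q^n)\to0$;*
- *the process $(s^n,\beta^n)$ converges to $(s',\beta')$ in finite-dimensional distributions;*
- *$\limsup\,[d(s,s^n)+\mu(\beta\ne\beta^n)]\le\sqrt{2\delta}+\sqrt{2\delta'}+6\Delta$.*

*Proof.* Let $W_k,W'_k$ be the weights of $\beta_k,\beta'_k$, and fix $\varepsilon>0$. We first lower $F$ by adding an almost invariant label. Choose a law $\nu$ on a large finite set $Z\ni0$ with
$$\nu(0)\ge1-\varepsilon,\qquad(r-1)H(\nu)\ge2\log|A|+r\log2-c.$$
For a weight $W$, form $W^\nu$ by adding an independent $\nu$-distributed label that is equal at the two ends of each edge. Then
$$F(W^\nu)=F(W)-(r-1)H(\nu).$$
Up to renaming letters, $(W_k^\nu)_k$ is the sequence of weights of the partition $(\beta,\mathrm{id}_Z)$ of $X\times Z$, with trivial action on $Z$. So Proposition 4.1 applies to it, and likewise to $(W_k'^\nu)_k$.

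**Step 1: descend.** Fix $K$. Take increasingly tall Rokhlin towers for $s_1$, and split each $\beta_K$-name class of the base in proportions $\nu$. This gives maps $\zeta^n:X\to Z$, constant on columns, such that $(\beta_K,\zeta^n)$ has limiting law $\pi_K\otimes\nu$ and $\mu(\zeta^n\ne\zeta^ns_1)\to0$.

Let $V$ be a limit of the weights of $(\beta_K,\zeta^n)$. The identity
$$F_s(\gamma)=H(\gamma|\gamma s_1)-\sum_{i\ge2}I(\gamma;\gamma s_i)\tag{4}$$
shows that $F(V)\le F(W_K)$. With trivial $Q^n$, we therefore have an $F(W_K)$-realization of $V$.

Because $\nu(0)\ge1-\varepsilon$, the edge laws of $V$ and $W_K^\nu$ are within $3\varepsilon$. Pass to $W_K^\nu$ by Proposition 3.4, and then to $W_0^\nu$ by Proposition 4.1(a). Since $F(W_K)\to c$, diagonalizing over $K$ gives a $c$-realization of $W_0^\nu$. We have moved at most $3\varepsilon+\sqrt{2\delta}$, and the $A$-labels still equal $\beta$ outside measure $o(1)$.

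**Step 2: change the letters.** Couple letters $a,a'$ having the laws of $\beta,\beta'$ so that $P(a\ne a')\le\Delta$. Define a weight $T$ on $A\times A$ by drawing an edge from $W_0$ and adding $a'$ at each end, conditionally independently given that end's letter $a$. Define $T'$ from $W'_0$ by adding $a$ in the same way. These weights have the same vertex law, and their edge laws are within $2\Delta+\Delta+2\Delta=5\Delta$.

Let $S$ be $W_0$ with a mark $a'$ on $s_1$-edges, drawn conditionally on the tail letter. Define $S'$ symmetrically. Then
$$F(S)=F(T)=F(W_0)+H(a'|a)\le2\log|A|,$$
and similarly $F(S')=F(T')\le2\log|A|$. We obtain $c$-realizations successively along
$$W_0^\nu\to S^\nu\to T^\nu\to T'^\nu\to S'^\nu\to W_0'^\nu .$$

The first, third and fifth arrows use Proposition 3.4. They move at most $0$, $5\Delta$ and $0$, respectively.

For the second arrow, regard the mark as part of the vertex label. Given the vertex law and the old edge laws, $T^\nu$ uniquely maximizes $F$. Since $F(T^\nu)=F(S^\nu)$, inequality (1) forces the weights to converge to $T^\nu$.

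For the fourth arrow, regard $a$ as a mark on $s_1$-edges. In all, the $A$-labels have changed on measure at most $\Delta+o(1)$.

**Step 3: ascend.** Fix a new $K$ and pass to $W_K'^\nu$ by Proposition 4.1(b), moving at most $\sqrt{2\delta'}$. For each $i\ge2$, replace the diagonal law on $Z^2$ by $\nu\otimes\nu$. The resulting weight has $F=F(W'_K)\ge c$. So Proposition 3.4 realizes it with $H(Q^n)\to0$, moving at most $2\varepsilon$.

The $Z$-label $\zeta^n$ still satisfies $\mu(\zeta^n\ne\zeta^ns_1^n)\to0$. Record its values in $Q^n$ on this exceptional set, and on a set of measure $o(1)$ meeting almost every $s_1^n$-orbit. These records determine $\zeta^n$, so it can be discarded.

Let $\beta^n$ be the root letter of the remaining label. By the support of $W'_K$, that label equals $(\beta^n)_K$ outside measure $o(1)$. Record the exceptions in $Q^n$ too. Finally, diagonalize as $K\to\infty$ and $\varepsilon\to0$. ∎

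## 5. Proof of Theorem A

We first show that two actions as in Theorem A with the same f-invariant $c$ are OE. Let their orbit relations be $\mathcal R$ on $X$ and $\mathcal R'$ on $X'$.

A *presentation* of $\mathcal R$ is a pair $\mathbf x=(s,\alpha)$, where $s\in\mathfrak S$ and $\alpha:X\to\mathbb N$ is a finite generating partition. Define presentations $\mathbf y$ of $\mathcal R'$ in the same way. On pairs over the same space, use the metric $d(s,\tilde s)+\mu(\alpha\ne\tilde\alpha)$, also denoted $d$.

Put $\delta_k(\mathbf x)=F_s(\alpha_k)-c$. Let $\Delta_k(\mathbf x,\mathbf y)$ be the largest distance between corresponding edge laws at level $k$. Define
$$\operatorname{gap}(\mathbf x,\mathbf y)=\inf_{k\ge1}\Big(\tfrac1k+\sqrt{2\delta_k(\mathbf x)}+\sqrt{2\delta_k(\mathbf y)}+6\Delta_k(\mathbf x,\mathbf y)\Big).$$

**Claim.** *If $\operatorname{gap}(\mathbf x,\mathbf y)<\varepsilon$, there are presentations $\tilde{\mathbf x}$ with $d(\mathbf x,\tilde{\mathbf x})<\varepsilon$ and $\operatorname{gap}(\tilde{\mathbf x},\mathbf y)$ arbitrarily small.*

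Apply Proposition 4.2 to the level-$k$ partitions, for a $k$ witnessing the hypothesis. Let $\bar\alpha^n$ be the root letter of $\beta^n$. Convergence of the processes gives $\beta^n=(\bar\alpha^n)_k$ outside measure $o(1)$. So we may assume that $\bar\alpha^n\vee Q^n$ generates, still with $H(Q^n)\to0$.

The largest atom of $Q^n$ has measure tending to $1$. Let $\alpha^n$ equal $\bar\alpha^n$ on that atom, and encode $(\bar\alpha^n,Q^n)$ by unused integers elsewhere. Then $\mathbf x^n=(s^n,\alpha^n)$ is a presentation, and $d(\mathbf x,\mathbf x^n)<\varepsilon$ for large $n$. For each fixed $j$ we have $\Delta_j(\mathbf x^n,\mathbf y)\to0$. Since $H(Q^n)\to0$, we also have $\delta_j(\mathbf x^n)\to\delta_j(\mathbf y)$. As $\delta_j(\mathbf y)\to0$ for $j\to\infty$, the claim follows.

Now consider all pairs $(s,\alpha)$ in which the $s_i$ lie in the full group of $\mathcal R$ and $\alpha:X\to\mathbb N$ is measurable, possibly with infinite range. This space is $d$-complete. Let $\mathcal G$ be the subset where $s$ generates $\mathcal R$ and $\alpha$ generates the $\sigma$-algebra under $s$. It is a $G_\delta$, since it is defined by the following open conditions, for all $j$:

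- Each member of a fixed generating tuple for $\mathcal R$ agrees piecewise with finitely many words in $s$, on a set of measure greater than $1-1/j$.
- Each set in a fixed countable dense family is at distance less than $1/j$ from a finite Boolean combination of translates of atoms of $\alpha$.

Thus $\mathcal G$ has a compatible complete metric $d^*$. For a presentation $\mathbf x$, choose $0<\varepsilon_n(\mathbf x)<2^{-n}$ so that its $d$-ball of that radius in $\mathcal G$ lies in its $d^*$-ball of radius $2^{-n}$. Do the same for $\mathcal R'$.

By the claim, we can start with $\operatorname{gap}(\mathbf x_1,\mathbf y_1)<\varepsilon_1(\mathbf x_1)$. Suppose $\operatorname{gap}(\mathbf x_n,\mathbf y_n)<\varepsilon_n(\mathbf x_n)$. Applying the claim on each side in turn, choose
$$d(\mathbf x_n,\mathbf x_{n+1})<\varepsilon_n(\mathbf x_n),\qquad\operatorname{gap}(\mathbf x_{n+1},\mathbf y_n)<\varepsilon_n(\mathbf y_n),$$
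$$d(\mathbf y_n,\mathbf y_{n+1})<\varepsilon_n(\mathbf y_n),\qquad\operatorname{gap}(\mathbf x_{n+1},\mathbf y_{n+1})<\varepsilon_{n+1}(\mathbf x_{n+1}).$$
Both sequences are $d^*$-Cauchy. Their limits generate the respective relations and $\sigma$-algebras. Since the gaps tend to zero, the limits define the same process on $\mathbb N^{\mathbb F_r}$. The limit actions are therefore conjugate, and $\mathcal R\cong\mathcal R'$.

It remains to find, for each $c$, one action with $f=c$ that is OE to a Bernoulli shift. Choose $n$ and a nontrivial finite base $(K,\kappa)$ with
$$H(\kappa)-(r-1)\log n=c.$$
Let $\mathbb F_r$ act on $\mathbb Z/n\times K^{\mathbb F_r}$, with each generator adding $1$ in the first coordinate. This action is free and ergodic. A ball in the Cayley tree has one more vertex than it has edges, so $F(\alpha^{(k)})=c$ for the coordinate partition $\alpha$ and every $k$.

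The orbit relation restricted to $\{0\}\times K^{\mathbb F_r}$ is that of a Bernoulli shift over a subgroup of index $n$. By [B2], the action is SOE to every Bernoulli shift over $\mathbb F_r$. The costs agree, so it is OE to them. ∎

## 6. Proof of Theorem B

Conditioning on a finite variable $J$ changes a mutual information by at most $H(J)$. So subdividing the maps of $\Phi$ into finitely many pieces changes $F_\Phi$ by an amount bounded independently of $\gamma$. It follows that the conditions in Theorem B depend only on the graph of the treeing.

**Necessity.** For large $r$, some restriction $\mathcal R|Y$ is generated by a Bernoulli shift $s$ of $\mathbb F_r$ with finite base. Partition $X\setminus Y$ into finitely many pieces and inject each into $Y$ along $\mathcal R$. Together with $s$, these injections form a treeing $\Phi$ of cost greater than $1$ with a finite generating partition. Concavity of entropy gives $F_\Phi(\gamma)\ge\mu(Y)F_s(\gamma|_Y)$, which is bounded below.

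**Sufficiency.** By a theorem of Tucker-Drob [T, Theorem 1.9], every ergodic locally countable measure-preserving graph has an ergodic hyperfinite subgraph. After subdividing, write
$$\Phi=\Phi_1\sqcup\dots\sqcup\Phi_r,$$
where $\Phi_1$ generates an ergodic hyperfinite relation $\mathcal E$, and every other $\Phi_i$ has cost $u=(\operatorname{cost}\Phi-1)/(r-1)\le1$.

Take an adapted generating partition $\alpha$ with an atom of irrational measure. The algebra $\mathcal A=\mathcal B_{\Phi_1}(\alpha)$ is generated by the map $\Pi$ that sends a point to the isomorphism class of its rooted, labelled $\Phi_1$-component.

The map $\Pi$ is injective on almost every $\mathcal E$-class. Otherwise, by ergodicity, almost every component has a nontrivial automorphism preserving labels and orientations. Such an automorphism fixes no vertex or edge, so it is a translation. Components of a hyperfinite treeing have at most two ends [A]. Hence $\Pi$ would take finitely many values on each class. By ergodicity, the factor $\mathcal A$ would be finite and uniform, contradicting the choice of $\alpha$.

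The factor relation therefore has a treeing of cost $1$, and it is ergodic and hyperfinite. Choose $Y\in\mathcal A$ of measure $u$. By Dye's theorem, the factor relation on $Y$ is generated by a copy of the $2$-shift. Lift that transformation to $s_1:Y\to Y$. Then $s_1$ generates $\mathcal E|Y$ and is $(\Phi_1,\alpha)$-expressible, and $\mathcal B_{s_1}(\xi_0)=\mathcal A|Y$ for a two-set partition $\xi_0$.

For each $i\ge2$, partition $Y$ into sets $Y_\phi\in\mathcal A$, indexed by $\phi\in\Phi_i$, with $\mu(Y_\phi)=\mu(D_\phi)$. Choose $(\Phi_1,\alpha)$-expressible bijections $\psi_\phi:Y_\phi\to D_\phi$ and $\psi'_\phi:D'_\phi\to Y_\phi$. Put
$$s_i=\psi'_\phi\,\phi\,\psi_\phi\quad\text{on }Y_\phi.$$
The action $s$ generates $\mathcal R|Y$, which has cost $r$. So it is free and ergodic.

The $\xi_0$-name of $y$ under $s$ determines $\Pi$ along the orbit of $y$. It thus determines each labelled $\Phi_1$-component, together with the maps $\psi_\phi,\psi'_\phi$ on it. The $s_i$ specify how these components are joined. We recover the $\alpha$-labelled $\Phi$-tree of $y$, and hence $y$. So $\xi_0$ generates for $s$.

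Finally, let $\gamma$ be any partition of $Y$. Below, $O(1)$ is independent of $\gamma$. Apply Krieger's generator theorem to the $s_1$-factor generated by $\gamma\vee\xi_0$. It gives a generator $\xi$ of that factor with
$$H_Y(\xi)\le H_Y(\gamma|\gamma s_1)+2\log2 .$$
All the partitions $\gamma\psi_\phi^{-1}$ and $\gamma\psi'_\phi$ are $\mathcal B_{\Phi_1}(\alpha\vee\xi)$-measurable. By Lemma 2.1(c), some $\gamma'$ refining them satisfies
$$F_{\Phi_1}(\gamma')\le H(\alpha\vee\xi)+1\le uH_Y(\gamma|\gamma s_1)+O(1).$$
For $i\ge2$,
$$\sum_{\phi\in\Phi_i}\mu(D_\phi)I_{D_\phi}(\gamma';\gamma'\phi)\ge\sum_{\phi\in\Phi_i}\mu(Y_\phi)I_{Y_\phi}(\gamma;\gamma s_i)\ge uI_Y(\gamma;\gamma s_i)-O(1).$$
By (4), $F_\Phi(\gamma')\le uF_s(\gamma)+O(1)$. So $F_s$ is bounded below, and Theorem A applies to $s$. ∎

## 7. Proof of Theorem C

Let $\Gamma\curvearrowright X$ be as in part 2. The group acts properly and cocompactly on a complex $\mathcal C$, which is a tree or a triangulation of $\mathbb H^2$. Let $V$ be its vertex set. Choose a finite-index subgroup $\Lambda$ acting freely, with quotient $\Sigma$ a finite graph or a closed orientable surface. Let $\mathsf v,\mathsf e,\mathsf p$ be the numbers of vertices, edges and faces of $\Sigma$.

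On $X_V=\Gamma\backslash(V\times X)$, consider the relation whose classes are the images of the sets $V\times\{x\}$. Concretely, $X_V=\bigsqcup_j\{v_j\}\times X_j$, where the $v_j$ represent the vertex orbits and $X_j$ is a fundamental domain for the finite stabilizer $\Gamma_{v_j}$. This relation is SOE to the given action. We verify the conditions of Theorem B for it.

### The treeing

If $\mathcal C$ is a tree, use all its edges. Otherwise we use the planar duality construction of [CGMT]. That paper proves that an aperiodic, locally finite, measure-preserving graph with no two-ended components has a measurable spanning forest of one-ended trees. Apply this to the dual graph on the faces.

Each face now points across one side, toward the end of its tree. It also has a finite *height*, the length of the longest directed path into it. Delete the sides that are pointed across.

The remaining graph is acyclic, since a cycle would trap an infinite dual ray. Any deleted side of a face, other than the one it points across, was deleted by a face of smaller height. By induction on height, the endpoints of every deleted edge remain connected. So we obtain a treeing.

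Each face deletes one edge, and different faces delete different edges. In both cases the treeing therefore has normalized cost $(\mathsf e-\mathsf p)/\mathsf v>1$. The unnormalized mass of $X_V$ is $\mathsf v/[\Gamma:\Lambda]$, so the original action has cost $1-\chi(\Gamma)$.

### A finite generating partition

Write the full $1$-skeleton as finitely many partial maps $(v_j,x)\mapsto(v_l,gx)$, each with a fixed $g\in\Gamma$. Let $\alpha$ generate for $\Gamma$. Label $(v_j,x)$ by:

- the index $j$ and the tuple $(\alpha(kx))_{k\in\Gamma_{v_j}}$;
- the names of its deleted edges and, for each, the two-letter word going around the face that deleted it.

By induction on height, the labelled tree determines the labelled $1$-skeleton. That in turn determines every $\alpha(gx)$, and hence $x$. So this finite partition generates.

### The entropy bound

Lift the treeing to $\Lambda\backslash(V\times X)=V(\Sigma)\times X$. Pulling back a partition preserves $F$, so it suffices to bound $F$ below there. We may use the graphing $\Phi$ with one partial map for each edge of $\Sigma$. Fix a partition $\gamma$.

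An *$n$-cover* assigns a permutation in $S_n$ to each edge of $\Sigma$, taken with a fixed orientation, with trivial product around every face. The number of $n$-covers is
$$(n!)^{\mathsf v-1}|\operatorname{Hom}(\Lambda,S_n)|\ge(n!)^{\mathsf e-\mathsf p}.$$
For graphs this is immediate. For genus $g$ it follows from the classical formula
$$|\operatorname{Hom}(\Lambda,S_n)|=(n!)^{2g-1}\sum_{\varrho\in\operatorname{Irr}S_n}(\dim\varrho)^{2-2g}.$$

A uniformly random $n$-cover is connected with probability tending to $1$. Each nonidentity element of $\Lambda$ has $o(n)$ fixed points in expectation. For free groups these are classical results of Dixon and Nica. For surfaces they are [LS, Theorem 1.12] and [MP, Theorem 1.2]. So for large $n$ there is a family $\mathcal F_n$ of at least half of the $n$-covers, all connected, that converge locally to $\mathcal C$ uniformly over $\mathcal F_n$.

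Fix $\varepsilon>0$. Decorate vertices by $\gamma$. Decorate faces by their pointers and their heights truncated at $L$, where heights at least $L$ have frequency below $\varepsilon$. By weak containment, this process is a weak limit of finite-range factors of independent labels. Evaluate such a factor on independent labels on a cover. Chebyshev's inequality shows that, for large $n$, every cover in $\mathcal F_n$ has a decoration whose statistics on adjacent cells are within $\varepsilon$ of the true ones.

In the surface case, all but $O(\varepsilon)n$ faces point to a face of strictly greater recorded height. Their pointers form a forest. Extend it to a spanning tree of the dual graph, adding $O(\varepsilon)n$ edges. Let $G$ be the set of edges not crossed by that tree. In the graph case, let $G$ contain all edges.

Regard $G$ as a family of partial permutations indexed by the edges of $\Sigma$. It has three properties.

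1. It has at most $(\mathsf e-\mathsf p)n+1$ edges.
2. Its vertex decoration $\gamma_n$ satisfies $F_G(\gamma_n)\le F_\Phi(\gamma)+1$ if $\varepsilon$ is small. Indeed, its vertex and edge statistics are within $O(\varepsilon)$ of those of $(\Phi,\gamma)$.
3. It determines the cover. A leaf of the dual tree has exactly one missing side, which the face relation forces in any cover extending $G$. Remove leaves repeatedly.

We now count the possible pairs $(G,\gamma_n)$. There are polynomially many tables of vertex-label counts and edge-label counts $N_e(a,b)$. For each table, there are at most $\exp(\mathsf vnH(\gamma_n))$ labellings, and at most $4^{\mathsf en}$ choices of domains and ranges. Given these, the number of partial permutations over $e$ is at most
$$\frac{\prod_aN_e(a,\cdot)!\ \prod_bN_e(\cdot,b)!}{\prod_{a,b}N_e(a,b)!}=N_e!\,\exp\big(-N_eI_e+O(\log n)\big),$$
where $N_e$ is the total of the table and $I_e$ is its mutual information. Since $N_e!\le n^{N_e}$, properties 1–3 give
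$$\tfrac12(n!)^{\mathsf e-\mathsf p}\le4^{\mathsf en}\,n^{(\mathsf e-\mathsf p)n+1}\exp\big(\mathsf vn(F_\Phi(\gamma)+1)+O(\log n)\big).$$
By Stirling's formula,
$$F_\Phi(\gamma)\ge-1-(1+\log4)\,\mathsf e/\mathsf v .$$
This bound is independent of $\gamma$. Theorem B now proves part 2.

### Arbitrary bases and the OE classification

Since $\Gamma$ contains $\mathbb Z$, Bernoulli shifts over $\Gamma$ with equal base entropy are conjugate (Ornstein and Stepin; see [B2, §1]). Part 2 therefore covers every base of finite entropy.

For infinite entropy, the shift is conjugate to $\{0,1\}^\Gamma\times[0,1]^\Gamma$. An SOE between free ergodic actions persists after multiplying each by its Bernoulli shift with base $[0,1]$ (compare [MRV]). To see this, retract the space along orbits onto the domain $Y$ of the SOE, and encode the labels in each fibre as one uniform label. The restricted product is then $\mathcal R|Y$ with independent uniform labels on each class, which depends only on $\mathcal R|Y$. On the $\mathbb F_2$ side, the product is again Bernoulli. This proves part 1.

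All the actions in Theorem C are thus SOE, and an action of $\Gamma$ among them has cost $1-\chi(\Gamma)\in(1,\infty)$. The classification up to OE follows from the facts about cost in §2. ∎
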